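\documentclass[twocolumn,showpacs,amsmath,amssymb]{revtex4}
\usepackage{bm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\mathsf{T}}

\begin{document}

\title{How well can a heuristic probe a mean-field spin glass?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heuristics for spin glasses are observed to make a fixed percentage error on the ground-state energy and to reach the ground state with a probability that is exponentially small in the number $N$ of spins. We prove both laws in the Sherrington-Kirkpatrick model for every algorithm that makes $tN$ adaptive linear measurements of the couplings. This includes simulated annealing and parallel tempering run for $t$ sweeps in all. At large $t$ the smallest achievable excess energy per spin is $(1+o(1))\kappa/t$, with $\kappa$ given explicitly by the Parisi order parameter. It is attained by reading the local fields one spin at a time. On a typical sample, the probability of finding the ground state is at most $\exp[-(1-o(1))\kappa^2N/t^2]$.
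\end{abstract}

\pacs{02.60.Pn Numerical optimization; 75.10.Nr Spin-glass and other random models}
\keywords{Spin glasses; combinatorial optimization; query complexity}

\maketitle

\section{Introduction}

Much of what is known numerically about spin glasses at zero temperature comes from heuristic algorithms, which are fast but may miss the optimum. In his survey, Martin~\cite{Martin04} describes a pattern common to these algorithms, drawing on experiments~\cite{SchreiberMartin99} with the Kernighan-Lin method~\cite{KernighanLin70} and others. As the number $N$ of spins grows, the energy found is self-averaging, it misses the ground-state energy $E_0$ by a fixed percentage, and the probability $P(E_0)$ of an exact hit decays exponentially. These laws are empirical. To make them theorems about all heuristics one must limit the work allowed, and one can then ask how the error depends on that limit.

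We answer this question for the Sherrington-Kirkpatrick (SK) model~\cite{SK75},
\begin{equation}
H(S)=-\tfrac12\,S^\T JS\ ,\qquad S\in\{-1,1\}^N .
\end{equation}
Here $J$ is symmetric, with independent centered Gaussian entries of variance $1/N$ above the diagonal and $2/N$ on it. (The diagonal only shifts $H$ by a constant.) As $N\to\infty$, $E_0/N$ tends in probability to a constant $e_0<0$.

Algorithms for this model have improved greatly. Montanari~\cite{Montanari19} and El~Alaoui, Montanari and Sellke~\cite{AMS21} showed that message passing comes within any $\varepsilon$ of $e_0$, assuming continuous replica symmetry breaking. That assumption has since been proved~\cite{Lopatto26,Chen26,OpenAI26}. Herman {\em et al.}~\cite{Herman26} reduced the cost to $O(1/\varepsilon)$ matrix-vector products, without settling whether this is optimal.

Much less is known in the other direction. The overlap-gap barrier for stable algorithms~\cite{HuangSellke21} lies at $e_0$ itself in this model, so it gives no percentage error. Dynamical equations~\cite{Dandi25} describe a given update rule, but do not bound all rules. Query lower bounds have been obtained for problems of linear algebra~\cite{Simchowitz18,KachamWoodruff23}. Here we prove a lower bound for the SK ground state that allows arbitrary linear measurements, and we match it, constant included.

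\section{Using Heuristics on a Budget}

A {\em measurement} returns the number $\tr(AJ)$ for a symmetric matrix $A$ chosen by the algorithm. A {\em heuristic of budget $t$} makes at most $tN$ measurements and then outputs a configuration $S$. Each choice may depend on all earlier answers and on a random seed. Computation and memory are free.

A local field $(Jv)_i$ is one measurement, and so is an energy $H(S)$. One Metropolis or heat-bath update therefore costs one measurement, and one sweep costs one unit of budget. The class thus contains quenches in random or sequential order, simulated annealing with any adaptive schedule, parallel tempering and population annealing, with sweeps summed over replicas. It also contains every method based on $t$ matrix-vector products.

{\em The Parisi solution ---}
We use the following known facts.

(i) For nonnegative, nondecreasing, integrable $\gamma$ on $[0,1)$, let $\Phi$ solve
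\begin{equation}
\partial_q\Phi+\tfrac12\left(\Phi_{xx}+\gamma(q)\Phi_x^2\right)=0 ,\quad \Phi(1,x)=|x| .
\label{eq:pde}
\end{equation}
The minimum over $\gamma$ of $\Phi(0,0)-\frac12\int_0^1q\gamma\,dq$ equals $|e_0|$~\cite{AuffingerChen17}. The minimizer is unique~\cite{CHL18}, and $\gamma$ denotes it from now on.

(ii) $\Phi$ is continuous, and it is convex and $1$-Lipschitz in $x$. For $q<1$, $\Phi_x$ is strictly increasing in $x$. For every $b<1$, all $x$-derivatives are continuous and bounded on $[0,b]\times\mathbb R$~\cite{CHL18}.

(iii) For a Brownian motion $B$, let
\begin{equation}
dX_q=\gamma(q)\Phi_x(q,X_q)\,dq+dB_q ,\quad X_0=0 .
\label{eq:sde}
\end{equation}
Put $\mu_q=\Phi_x(q,X_q)$, $U_q=\Phi_{xx}(q,X_q)$ and $\chi(q)=\E U_q$. Then $\mu_0=0$, $d\mu=U\,dB$ and $\chi'=-\gamma\,\E U^2$~\cite{CHL18}.

(iv) $\gamma$ is smooth and strictly increasing on $[0,1)$, and $\E\mu_q^2=q$ for all $q<1$ (Ref.~\cite{Chen26}, Theorem~1.3, with Ref.~\cite{CHL18}, Proposition~3). In particular $\E U_q^2=1$.

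These facts give
\begin{equation}
\int_0^1\chi\,dq=|e_0| ,\qquad \chi(q)=\int_q^1\gamma(s)\,ds .
\label{eq:chi}
\end{equation}
Indeed, the limit $\mu_1$ equals $\pm1$ by (iv), and $\mu_1X_1=|X_1|$ by convexity. It\^o's formula gives $\E|X_1|=\Phi(0,0)+\frac12\int q\gamma$, while $\E\mu_1X_1=\int\chi+\int q\gamma$. This proves the first identity. Next, $|\mu_1-\mu_s|=1-\mu_1\mu_s$ has first and second moments equal to $1-s$. H\"older's inequality then bounds $\int_s^1\chi=\E(\mu_1-\mu_s)(B_1-B_s)$ by $O((1-s)^{7/6})$. So $\chi(1^-)=0$, and the second identity follows from $\chi'=-\gamma$.

{\em Results ---}
Define the positive constant
\begin{equation}
\kappa=\frac14\left(\int_0^1\sqrt{\gamma(q)}\,\chi(q)\,dq\right)^2 .
\end{equation}

\begin{theorem}\label{th:lower}
For every $\varepsilon\in(0,1)$ there is a $t_0$ such that, for all $t\ge t_0$, $N\ge t^{80}$ and $x\ge0$, every heuristic of budget $t$ satisfies
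\begin{equation}
\Prob\left(\frac{H(S)}N\le e_0+\frac{(1-\varepsilon)\kappa}{t}-x\right)\le e^{-Nx^2} .
\label{eq:main}
\end{equation}
\end{theorem}

The probability is over the sample $J$ and the seed. The budget may grow like a small power of $N$; we have not tried to optimize that power.

\begin{corollary}\label{cor}
Fix $\varepsilon\in(0,1)$ and a large enough $t$, and let $N\to\infty$. For any heuristic of budget $t$:

{\rm (a)} the excess energy $H(S)/N-e_0$ is larger than $(1-\varepsilon)\kappa/t$, except with exponentially small probability;

{\rm (b)} for a set of samples of probability tending to $1$, the chance over the seed of returning a ground state obeys
\begin{equation}
P(E_0)\le\exp\left[-(1-\varepsilon)\kappa^2N/t^2\right] .
\end{equation}
\end{corollary}

For (a), apply Theorem~\ref{th:lower} with $\varepsilon/2$ and $x=\varepsilon\kappa/2t$. For (b), apply it with $\varepsilon/4$ and $x=(1-\varepsilon/2)\kappa/t$, then use Markov's inequality and $E_0/N\to e_0$. A smaller budget is a special case of a larger one, so both empirical laws hold at every fixed $t$. In particular, exponentially many independent starts are needed to hit the ground state.

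\begin{theorem}\label{th:upper}
For every $\varepsilon>0$ and every large enough $t$, there is a heuristic of budget $t$ for which $H(S)/N$ converges in probability, as $N\to\infty$, to a constant that is at most $e_0+(1+\varepsilon)\kappa/t$. All but a bounded number of its measurements are local fields.
\end{theorem}

Thus $(1+o(1))\kappa N/\varepsilon$ measurements are necessary and sufficient to come within $\varepsilon$ of $e_0$. It follows that the $O(1/\varepsilon)$ products of Ref.~\cite{Herman26} are optimal in order.

\section{Some Limits on Any Heuristic}

We now prove Theorem~\ref{th:lower}. The idea is that a heuristic gradually commits to its output, and each commitment changes the field on every spin. One measurement refreshes this field in only one direction, so the spins must be decided from information that lags behind. The Parisi equation tells us what this lag costs.

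Take $t$ large and set
\begin{equation*}
n=\lceil t^{14}\rceil ,\quad \delta=t^{-4} ,\quad r=\Big\lceil\frac{tN+1}n\Big\rceil ,\quad M=nr .
\end{equation*}
Write $\|\cdot\|$ for the Frobenius norm and $\preceq$ for the order on symmetric matrices. Constants in $O(\cdot)$ do not depend on $t$, $N$ or the heuristic.

{\em Removing luck ---}
Fix the seed. Let the heuristic also measure $SS^\T$ once $S$ is known. Orthonormalize its measurements, discard the redundant ones, and pad them to a list $A_1,\dots,A_M$. Since $\sqrt{N/2}\,J$ is a standard Gaussian vector in the space of symmetric matrices, the answers $g_k=\sqrt{N/2}\,\tr(A_kJ)$ are independent standard Gaussians. Moreover $-H(S)$ equals
\begin{equation}
G=\frac1{\sqrt{2N}}\sum_{k=1}^Mg_k\,S^\T A_kS .
\label{eq:G}
\end{equation}

More generally, call a {\em scheme} a filtration $(\F_k)_{0\le k\le M}$ together with:

(i) orthonormal symmetric matrices $A_k$, where $A_k$ is $\F_{k-1}$-measurable;

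(ii) standard Gaussians $g_k$, where $g_k$ is $\F_k$-measurable and independent of $\F_{k-1}$;

(iii) an $\F_M$-measurable configuration $S$.

\noindent Its gain $G$ is defined by Eq.~(\ref{eq:G}). {\em Round $j$} consists of the indices $(j-1)r<k\le jr$. Let $m_j$ and $C_j$ be the mean and covariance matrix of $S$ given $\F_{jr}$. The scheme is {\em pinned} if $\E\|C_j\|^2\le N^2/n^4$ for $0\le j\le n$.

\begin{proposition}\label{prop}
For every $\varepsilon>0$, all large $t$ and all $N\ge t^{80}$, every pinned scheme has $\E G/N\le|e_0|-(1-\varepsilon)\kappa/t$.
\end{proposition}

Let us first deduce the theorem. Let $p>0$ be the probability in Eq.~(\ref{eq:main}), and work under the law $Q$ of $g$ conditioned on that event.

We apply the pinning argument of Refs.~\cite{Montanari08,RaghavendraTan12}. Revealing the spin $S_i$ lowers $\E\tr C_j$ by at least $\E\sum_l(C_j)_{il}^2$, as one sees by linear regression on $S_i$. Revealing a uniformly random spin therefore lowers it by at least $\E\|C_j\|^2/N$. Since $\tr C_j\le N$, the average of $\E\|C_j\|^2$ over $K$ successive revelations is at most $N^2/K$. Take $K=(n+1)n^4$ and sum over $j$. We obtain a fixed set $V$ of at most $K$ sites for which the filtration $\F_k=\sigma(S_V,g_1,\dots,g_k)$ satisfies the pinning condition.

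Under $Q$ the $g_k$ are no longer Gaussian. Let $\hat g_k$ be the image of $g_k$ under the increasing map that sends its law given $\F_{k-1}$ to the standard Gaussian. With $\hat g$ in place of $g$ we have a pinned scheme, of gain $\hat G$. Talagrand's inequality~\cite{Talagrand96} bounds the conditional mean of $(g_k-\hat g_k)^2$ by twice the conditional relative entropy with respect to the standard Gaussian. By the chain rule,
\begin{equation*}
\E_Q|g-\hat g|^2\le2\left[\log(1/p)+K\log2\right] .
\end{equation*}
Bessel's inequality gives $G-\hat G\le\sqrt{N/2}\,|g-\hat g|$. Using Proposition~\ref{prop} with $\varepsilon/2$, we get
\begin{multline*}
|e_0|-\frac{(1-\varepsilon)\kappa}t+x\le\frac{\E_QG}N\\
\le|e_0|-\frac{(1-\varepsilon/2)\kappa}t+\sqrt{\frac{\log(1/p)}N}+\sqrt{\frac KN} .
\end{multline*}
As $\sqrt{K/N}=O(t^{-5})$, this gives $p\le e^{-Nx^2}$ for large $t$. Averaging over the seed proves Theorem~\ref{th:lower}. The rest of the section proves Proposition~\ref{prop}.

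{\em From energy to fields ---}
Put $z_k(y)=\sqrt{2/N}\,A_ky$, and for $k$ in round $j$ put $z_k=z_k(m_{j-1})$. Let $d_j=m_j-m_{j-1}$, so that $\sum_j\E|d_j|^2\le N$. Let $J_j=\sqrt{2/N}\sum g_kA_k$, the sum running over round $j$. Then $G=\frac12\sum_jS^\T J_jS$.

The matrix $J_j$ is $\F_{jr}$-measurable and has mean zero given $\F_{(j-1)r}$. Hence
\begin{equation*}
\E S^\T J_jS=2\,\E S^\T J_jm_{j-1}+\E d_j^\T J_jd_j+\E\tr(J_jC_j) .
\end{equation*}
Now $\|J_j\|$ is $\sqrt{2/N}$ times the length of $r$ independent Gaussians, and this length exceeds $\sqrt r$ by $O(1)$ in mean. Since $|d_j|^2\le4N$, the middle terms sum to $O(N\sqrt{r/N}+n\sqrt N)$. By pinning and Cauchy-Schwarz, the last terms sum to $O(N\sqrt{r/N}/n)$. Therefore
\begin{equation}
\E G=\E\Big[S\cdot\sum_kg_kz_k\Big]+O(Nt^{-6}) .
\label{eq:field}
\end{equation}

{\em How much field can be revealed ---}
Let $q_j=\max_{l\le j}|m_l|^2/N$ and $q_{-1}=0$. Note that $q_n=1$. We claim that there is a random matrix $\Theta\succeq0$, with $\E\tr\Theta=O(Nt^{-9})$, such that for all $1\le j\le n$
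\begin{equation}
\sum_{k\le jr}z_kz_k^\T\preceq(q_{j-1}+\delta/2)\,\Id+\Theta .
\label{eq:cap}
\end{equation}

Let $\Gamma$ be the sum of $yy^\T$ over the following vectors $y$: the vectors $z_k-z_k(S)$ for $k\le M$, and the vectors $z_k(S-m_l)$ for $l<n$ and $k\le lr$. When $k\le lr$, $A_k$ is $\F_{lr}$-measurable, so
\begin{equation*}
\E|z_k(S-m_l)|^2=\frac2N\E\tr(A_k^2C_l)\le\frac2N\E\|C_l\|\le\frac2{n^2} .
\end{equation*}
For $k$ in round $j$ we have $z_k(S)-z_k=z_k(d_j)+z_k(S-m_j)$, and $|z_k(d_j)|^2\le2|d_j|^2/N$. It follows that $\E\tr\Gamma\le4r+4M/n^2+2M/n=O(tN/n)$.

Let $u$ be a unit vector. Bessel's inequality, applied to the symmetric part of $u\,m_{j-1}^\T$, gives
\begin{equation*}
\sum_{k\le jr}\big(u\cdot z_k(m_{j-1})\big)^2\le q_{j-1}+\frac{(u\cdot m_{j-1})^2}N .
\end{equation*}
The difference $z_k-z_k(m_{j-1})$ vanishes in round $j$. In earlier rounds it equals $[z_k-z_k(S)]+z_k(S-m_{j-1})$. So the squares of its components along $u$, summed over $k\le jr$, total at most $2u^\T\Gamma u$. Using $(a+b)^2\le(1+\delta/2)a^2+(1+2/\delta)b^2$, we obtain Eq.~(\ref{eq:cap}) with
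\begin{equation*}
\Theta=\frac2N\sum_{l<n}m_lm_l^\T+\frac6\delta\,\Gamma .
\end{equation*}
Its mean trace is at most $2n+O(tN/n\delta)=O(Nt^{-9})$, as claimed.

For $k$ in round $j$, put $\tilde z_{k,i}=z_{k,i}$ if $\sum_{l\le k}z_{l,i}^2\le q_{j-1}+\delta$, and $\tilde z_{k,i}=0$ otherwise. Then $\tilde z_k$ is $\F_{k-1}$-measurable, and $\sum_{l\le k}\tilde z_{l,i}^2\le q_{j-1}+\delta$. By Eq.~(\ref{eq:cap}), only sites with $\Theta_{ii}>\delta/2$ are affected, and their mean number is $O(Nt^{-5})$. Also $\E|\sum_kg_k(z_k-\tilde z_k)|^2\le2M$. By Cauchy-Schwarz, replacing $z_k$ by $\tilde z_k$ in Eq.~(\ref{eq:field}) costs $O(Nt^{-2})$.

{\em The price of lagging ---}
The next step adapts the duality between the Parisi equation and martingale control~\cite{AuffingerChen17,AMS21,Mourrat23}. Let a clock $q$ run from $0$ to $1$. It pauses at $q_{j-1}$ while round $j$ is carried out. It then advances to $q_j$, and during this advance we set $m(q)=m_j$. Define
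\begin{align*}
Y_i&=\sum_kg_k\tilde z_{k,i}+\int_0^q\gamma(s)\,m_i(s)\,ds ,\\
\Lambda_i&=q+\delta-\sum_k\tilde z_{k,i}^2\ \ge0 ,
\end{align*}
where the sums run over the measurements made so far. We call $\Lambda_i$ the {\em lag} of spin $i$. With $Z$ an auxiliary standard Gaussian, consider
\begin{equation*}
\Psi=\sum_i\E_Z\,\Phi\big(q,Y_i+\sqrt{\Lambda_i}\,Z\big) .
\end{equation*}

Initially $\Psi\le N[\Phi(0,0)+\sqrt\delta]$. A measurement adds to $Y_i$ a centered Gaussian whose variance is removed from $\Lambda_i$, so it leaves the conditional mean of $\Psi$ unchanged. While the clock advances, Eq.~(\ref{eq:pde}) gives
\begin{equation*}
\frac{d\Psi}{dq}=\frac\gamma2\sum_i\left(m_i^2-\mathcal D_i\right) ,
\end{equation*}
where
\begin{equation*}
\mathcal D_i=\E_Z\big[\Phi_x(q,Y_i+\sqrt{\Lambda_i}\,Z)-m_i\big]^2 .
\end{equation*}
At the end, $\Psi\ge\sum_i|Y_i|\ge S\cdot Y$.

The weight $\int_{q_{j-1}}^{q_j}\gamma$ is $\F_{jr}$-measurable, so $\E\int\gamma\,S\cdot m\,dq=\E\int\gamma|m|^2dq$. Furthermore $|m(q)|^2=Nq_j\ge Nq$ whenever the clock is advancing. Combining these relations with Eq.~(\ref{eq:field}) and the Parisi formula, we find
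\begin{align}
\E G/N&\le|e_0|-D+O(t^{-2}) ,\label{eq:deficit}\\
D&=\frac1{2N}\,\E\int_0^1\gamma\sum_i\mathcal D_i\,dq .\nonumber
\end{align}
The quantity $\mathcal D_i$ is at least the variance over $Z$ of the $\Phi_x$ term. Gaussian integration by parts and Cauchy-Schwarz then give
\begin{equation}
\mathcal D_i\ge\Lambda_i\bar U_i^2 ,\quad \bar U_i=\E_Z\Phi_{xx}(q,Y_i+\sqrt{\Lambda_i}\,Z) .
\label{eq:var}
\end{equation}

{\em One direction at a time ---}
The following deterministic lemma limits how small the lags can be kept.

\begin{lemma}\label{lem}
On an interval of length $h$, let $N\times N$ matrices $L(q)$ evolve by $dL/dq=\Id$, except for $R$ jumps of the form $L\to L-zz^\T$. Suppose $L\succeq0$ throughout, including after each jump. Then for any fixed diagonal $W\succeq0$,
\begin{equation*}
\int\tr(W^2L)\,dq\ge\frac{(h\tr W)^2}{2(R+N)} .
\end{equation*}
\end{lemma}

To prove it, take $s>0$, and let $f(x)=sx-x^2/2$ on $[0,s]$ and $f(x)=s^2/2$ beyond. Put $L'=W^{1/2}LW^{1/2}$. The quantity $\tr f(L')$ lies in $[0,Ns^2/2]$. Since $f'(x)\ge s-x$, its derivative between jumps is
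\begin{equation*}
\tr\big(Wf'(L')\big)\ge s\tr W-\tr(W^2L) .
\end{equation*}
At a jump the old and new eigenvalues of $L'$ interlace. As $f$ is nondecreasing with range $[0,s^2/2]$, $\tr f(L')$ drops by at most $s^2/2$. Hence
\begin{equation*}
\int\tr(W^2L)\,dq\ge sh\tr W-(R+N)s^2/2 .
\end{equation*}
Optimizing over $s$ proves the lemma.

{\em The constant ---}
Suppose Proposition~\ref{prop} fails. By Eq.~(\ref{eq:deficit}), there is then a sequence of pinned schemes with $t\to\infty$ and $\limsup tD<\kappa$. In particular $D\to0$. Choose the site $i$ uniformly at random and drop it from the notation. Fix $b<1$. Here $o(1)$ means convergence to zero in probability, uniformly in $q\le b$.

Interpolating the $g_k$ by independent Brownian bridges and changing time, we can write
\begin{equation*}
Y(q)=B\big(q+\delta-\Lambda(q)\big)+\int_0^q\gamma\,m\,ds
\end{equation*}
for a Brownian motion $B$ on an enlarged space. In particular $\sup|Y|$ is tight.

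We first show that $\Lambda=o(1)$. Fix $\lambda,y_0>0$. By continuity and strict monotonicity of $\Phi_x$, the variance of $\Phi_x(q,y+\sqrt\Lambda Z)$ is at least some $v>0$ when $q\le b$, $|y|\le y_0$ and $\lambda\le\Lambda\le2$. The lag grows at unit rate, only jumps down, and is at most $q+\delta$. So if $\delta<\lambda$ and $\Lambda(q)\ge2\lambda$, then $q\ge\lambda$ and $\Lambda\ge\lambda$ on $[q-\lambda,q]$. If also $q\le b$ and $\sup|Y|\le y_0$, this forces $\int\gamma\,\mathcal D\,dq\ge v\int_0^\lambda\gamma>0$. Since $D\to0$, the probability of this event tends to zero.

From $D\to0$ and $\Lambda=o(1)$ we get $\int_0^b\gamma|m-\Phi_x(q,Y)|\,dq=o(1)$. Let $X$ solve Eq.~(\ref{eq:sde}) with the same $B$. Gronwall's lemma, applied path by path, gives $Y=X+o(1)$. Thus $\bar U=U_q+o(1)$, and both sides are bounded.

Now cut $[0,b]$ into a fixed number $\nu$ of blocks. For the block with left end $a$ and length $h_a$, let $W_a$ be diagonal with entries $\sqrt{\gamma(a)}\,\inf\bar U_i$, the infimum taken over the block. Put
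\begin{equation*}
L=(q+\delta)\,\Id+\Theta-\sum_kz_kz_k^\T ,
\end{equation*}
again summing over the measurements made so far. Then $L\succeq0$ by Eq.~(\ref{eq:cap}), and $\Lambda_i\ge L_{ii}-\Theta_{ii}$. Lemma~\ref{lem} is deterministic, so it does not matter that $W_a$ and $\Theta$ depend on the future. The blocks contain at most $M$ jumps in all. By Eq.~(\ref{eq:var}), the lemma and Cauchy-Schwarz,
\begin{equation*}
2ND\ge\frac{\E\big(\sum_ah_a\tr W_a\big)^2}{2(M+\nu N)}-O_b(Nt^{-9}) .
\end{equation*}
Since $M/tN\to1$, Jensen's inequality gives
\begin{equation*}
\liminf tD\ge\frac14\Big(\sum_ah_a\sqrt{\gamma(a)}\;\E\inf_{\rm block}U_q\Big)^2 .
\end{equation*}
As the blocks are refined and then $b\to1$, the right side tends to $\kappa$. This contradiction proves Proposition~\ref{prop}.

\section{Building an Optimal Heuristic}

We turn to Theorem~\ref{th:upper}. As in Refs.~\cite{Montanari19,AMS21}, each spin follows Eq.~(\ref{eq:sde}). Filling the gaps between observations with private Gaussian noise is an idea of Ref.~\cite{Herman26}, and the exactly Gaussian fields used below are those of Reeves~\cite{Reeves25}. Partial updates have been studied for other problems~\cite{Rossetti24}. What is new here is that each spin reads its field at its own rate, proportional to $\sqrt\gamma\,U$. Spins that are nearly decided are seldom read.

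{\em One spin ---}
Let $s_0=t^{-2}$. A spin has access to a Brownian motion $B^*$ on $[s_0,1]$, its field, through finitely many {\em readings}. From these it builds a process $B$. On $[0,s_0]$, $B$ is a private Brownian motion. Between two consecutive readings, $B$ has the same total increment as $B^*$ and is filled in by a private Brownian bridge. Each reading time is decided by the time of the previous one, so $B$ is a Brownian motion.

The spin computes $X$, $\mu$ and $U$ from $B$. It makes a last reading at time $1$ and outputs $\mu_1=\pm1$. Let $\tau(s)$ be the last reading time up to $s$, with $\tau(s)=s$ for $s\le s_0$.

Put $I=2\sqrt\kappa$. Take $\eta>0$ and $b<1$, cut $[0,b]$ into blocks, and add the block $[b,1]$. In the block with left end $a$, the spin reads at time $a$ and also periodically, with a private uniform phase and period $\Delta_a/t$. Here
\begin{equation*}
\Delta_a=\frac{I+3\eta}{\sqrt{\gamma(a)}\,U_a+\eta}\quad(a<b) ,\qquad \Delta_b=1 .
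\end{equation*}
Readings scheduled before $s_0$ are skipped. As the blocks are refined, the mean number of periodic readings divided by $t$ tends to a limit that is at most $(I+\eta)/(I+3\eta)+1-b$.

For $s$ in the block, $\tau(s)\ge a$ is known at time $a$, so it is a stopping time. Given $B$, the mean of $s-\tau(s)$ is at most $\Delta_a/2t$. Hence
\begin{equation*}
s-\E\mu_{\tau(s)}^2=\E\int_{\tau(s)}^sU^2\le\frac{\lambda_a}t .
\end{equation*}
Here $\lambda_a=\frac12\E[\Delta_a\sup_{\rm block}U^2]$ for $a<b$. We may take $\lambda_b=1$, because $\E U^2=1$. As the blocks are refined, $\sum_a\lambda_a\int_{\rm block}\gamma$ tends to a limit that is at most $\frac12(I+3\eta)I+\int_b^1\gamma$.

Choose first $\eta$, then $b$, then the blocks, all independently of $t$. We can arrange two things. The mean number of periodic readings is at most $(1-\eta')t$ for some $\eta'>0$. And there is a continuous piecewise linear function $\lambda$, strictly above $\lambda_a$ on each closed block, with
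\begin{equation}
\int_0^1\gamma\lambda\,ds\le2\kappa\,(1+\varepsilon/2) .
\label{eq:lambda}
\end{equation}

On $[s_0,1]$ define
\begin{equation*}
\ell(s)=\min\big\{\lambda(s)/t ,\ s_0+t^{-1/2}(s-s_0)\big\}
\end{equation*}
and $q(s)=s-\ell(s)$. For large $t$, $q$ increases strictly from $q(s_0)=0$. The second term in the minimum is the smaller one on an initial interval of length $O(t^{-1/2})$. On that interval we add fixed readings spaced by $\ell/2$; there are $O(\sqrt t\log t)$ of them. We also add a reading at each corner of $\ell$. For large $t$ the mean number of readings is still below $t$, and
\begin{equation}
\E\mu_{\tau(s)}^2\ge q(s)+s_0/2 .
\label{eq:lead}
\end{equation}
This also holds for $s<s_0$ if we set $q(s)=s-s_0$ there.

The function $\rho=\sqrt{1-\ell'}$ is constant between readings, so $\int\rho\,dB^*=\int\rho\,dB$. We have $\chi\le1$ and $\int\ell'^2=O(t^{-3/2})$. Expanding the square root and integrating by parts with Eqs.~(\ref{eq:chi}) and (\ref{eq:lambda}), we get
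\begin{align}
\E\Big[\mu_1\int_{s_0}^1\rho\,dB^*\Big]&=\int_{s_0}^1\chi\sqrt{1-\ell'}\,ds\nonumber\\
&\ge|e_0|-\frac12\int_{s_0}^1\gamma\ell\,ds-O(t^{-3/2})\nonumber\\
&\ge|e_0|-(1+\varepsilon)\kappa/t
\label{eq:onespin}
\end{align}
for large $t$.

{\em Discrete increments ---}
Take a grid $s_0=\phi_0<\dots<\phi_\nu=1$ that contains the corners of $\ell$ and has mesh at most $s_0/8$. Give the spin a private delay $\zeta$, uniform on $[0,s_0/8]$, and set $T(s)=\tau((s-\zeta)_+)$. The function $F(s)=\E\mu_{T(s)}^2$ is continuous and nondecreasing, with $F(0)=0$. Since $q$ is $2$-Lipschitz, Eq.~(\ref{eq:lead}) gives $F(\phi_{l-1})\ge q(\phi_l)$.

We can therefore pick times $\theta_l\le\phi_{l-1}$ with $F(\theta_l)=q(\phi_l)$, for $1\le l\le\nu$. They increase with $l$. Put $\theta_0=0$ and
\begin{equation*}
d_l=\mu_{T(\theta_l)}-\mu_{T(\theta_{l-1})} ,\qquad c_l=q(\phi_l)-q(\phi_{l-1})>0 .
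\end{equation*}
The spin knows $d_l$ from its readings up to time $\phi_{l-1}$. By optional stopping,
\begin{equation}
\E d_ld_k=c_l\,\delta_{lk} ,\qquad \E\mu_1d_l=c_l .
\label{eq:orth}
\end{equation}

{\em All the spins ---}
Let each site run this procedure with its own private randomness. We must supply the fields. At stage $l=1,\dots,\nu$, the vector $d_l\in\mathbb R^N$ is known. Gram-Schmidt turns it into a unit vector $v_l$ orthogonal to $v_1,\dots,v_{l-1}$, chosen arbitrarily in case of degeneracy. Let $\Pi_l$ project orthogonally to $v_1,\dots,v_l$. With fresh standard Gaussians $\xi_{lk}$, define
\begin{equation*}
w_l=\sqrt N\,\Pi_lJv_l+\sum_{k\le l}\xi_{lk}v_k .
\end{equation*}
On $[\phi_{l-1},\phi_l]$, the field $B^*$ of site $i$ has total increment $\sqrt{\phi_l-\phi_{l-1}}\,w_{l,i}$ and is interpolated by a private bridge.

The vectors $w_l$ are never computed in full. A reading at site $i$ needs only the $i$th entry of a known linear combination of $w_1,\dots,w_l$. This takes one local field $(Jv)_i$, once the numbers $v_k^\T Jv_l$ have been measured. There are at most $\nu^2$ such numbers, and $\nu$ does not depend on $N$.

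Condition on the private randomness, the earlier $\xi$'s and $Jv_1,\dots,Jv_{l-1}$. Then $v_l$ is determined, and $\Pi_{l-1}J\Pi_{l-1}$ is still a Gaussian orthogonal matrix on the range of $\Pi_{l-1}$. So $w_l$ is a standard Gaussian vector independent of the past, and $v_l^\T Jv_l$ is centered Gaussian with variance $2/N$. The sites are therefore {\em exactly} independent copies of the one-spin procedure. By the law of large numbers, the budget is respected with probability tending to $1$. If it runs out, we stop and return any configuration.

Let $S_i$ be the output of site $i$. One more Gram-Schmidt step gives $v_{\nu+1}$, with $S=\sum_{l\le\nu+1}a_lv_l$ and $|a_l|\le\sqrt N$. Then
\begin{align*}
-H(S)&=\sum_{l\le\nu}a_l\,S\cdot\Pi_lJv_l+\frac12\sum_{l\le\nu+1}a_l^2\,v_l^\T Jv_l\\
&=\sum_{l\le\nu}\frac{a_l}{\sqrt N}\,S\cdot w_l+O(\sqrt N)
\end{align*}
in probability. By Eq.~(\ref{eq:orth}) and the law of large numbers, $a_l/\sqrt N\to\sqrt{c_l}$ and $S\cdot w_l/N\to\E\mu_1w_l$, where $w_l$ now denotes a single coordinate. Finally $\sum_l\sqrt{c_l}\,w_l=\int\rho\,dB^*$. Thus $-H(S)/N$ converges to the left side of Eq.~(\ref{eq:onespin}), and Theorem~\ref{th:upper} is proved.

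\section{Outlook}

In the SK model, a fixed percentage error and an exponentially small $P(E_0)$ are unavoidable for any heuristic that makes a bounded number of measurements per spin. The best error is $\kappa/t$ to leading order, and it is reached by a heuristic whose energy is self-averaging. General linear measurements bring no gain over local fields at this order.

Three questions remain open here. We have not shown that the power $t^{-2}$ in the bound on $P(E_0)$ is sharp. The Kernighan-Lin method inspects all the local fields after every flip, so it does not have a bounded budget in our sense. And on a finite-dimensional lattice $O(N)$ measurements reveal the whole sample, so a corresponding theorem for the Edwards-Anderson model will need another measure of work.

\end{document}
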